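\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\om}{\omega}
\newcommand{\hG}{\widehat G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cov}{Cov}

\begin{document}

\title[The VRJP is diffusive whenever it is transient]{Local Limit Theorems for the Vertex-Reinforced Jump Process in the Whole Transient Phase and Applications to the $\bH^{2|2}$ Sigma Model}
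\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K37; 60K35; 60F17; 82B44}
\keywords{Vertex-reinforced jump process, random conductance model, local limit theorem, hyperbolic sigma model, Gaussian free field.}

\begin{abstract}
We prove that the vertex-reinforced jump process on $\Z^d$, $d\ge3$, is diffusive for every constant weight at which it is transient. Diffusivity was previously known for large weights. We obtain a functional central limit theorem and, in the exchangeable time scale, quenched and annealed local limit theorems. The main new input is that the stationary mixing field has finite moments of all orders, positive and negative, throughout the transient phase. In the same range of weights, we show that the two-point function of the $\bH^{2|2}$ sigma model is asymptotic to a multiple of $|x|^{2-d}$ and has a diffusion pole, and that both bosonic components of the field scale to Gaussian free fields.
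\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Model}
Fix $d\ge3$ and a weight $W>0$, and write $x\sim y$ if $x,y\in\Z^d$ are nearest neighbours. The \emph{vertex-reinforced jump process (VRJP)} $(Y_t)_{t\ge0}$, first studied in \cite{DV}, starts at $0$ and jumps from its current position to a neighbour $y$ at rate $WL_y(t)$, where
\[
L_y(t):=1+\int_0^t\mathbf 1_{\{Y_s=y\}}\,ds.
\]
Its law is denoted by $\mathbf P$. The \emph{exchangeable time scale} and the time-changed process are
\begin{equation}\label{eq:time}
\Lambda(t):=\sum_{x}\big(L_x(t)^2-1\big),\qquad Z_s:=Y_{\Lambda^{-1}(s)}.
\end{equation}

The VRJP is described by a random Schr\"odinger operator \cite{STZ,SZ}. Let $\bP$ be the law of the stationary, $1$-dependent field $(\beta_x)_{x\in\Z^d}$ with
\[
\E\big[e^{-\sum_x\lambda_x\beta_x}\big]=\prod_{\{x,y\}:\,x\sim y}e^{-W(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1)}\prod_x(1+\lambda_x)^{-1/2}
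\]
for finitely supported $\lambda\ge0$, and set $Hf(x):=2\beta_xf(x)-W\sum_{y\sim x}f(y)$. Let $V_n$ be the ball of radius $n$ around $0$ in the graph distance. The restriction of $H$ to $V_n$ is positive definite, and we call its inverse $\hG_n$. Finally, put
\[
\eta_n(x):=W\,|\{y\notin V_n:y\sim x\}|,\qquad \psi_n:=\hG_n\eta_n\ \text{ on }V_n,\qquad \psi_n:=1\ \text{ off }V_n.
\]

\begin{theorem}[Phase transition]\label{thm:known}
\begin{enumerate}[(i)]
\item For each $x$, $(\psi_n(x))_n$ is a martingale in the filtration generated by $\beta|_{V_n}$. Its limit $\psi$ is a shift-covariant function of $\beta$ and satisfies $H\psi=0$. Further, $\hG_n$ increases to a finite kernel $\hG$.
\item Either $\psi\equiv0$ a.s.\ and $Y$ is recurrent, or $\psi>0$ everywhere a.s.\ and $Y$ is transient.
\item There is $W_c\in(0,\infty)$ such that $Y$ is recurrent for $W<W_c$ and transient for $W>W_c$.
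\end{enumerate}
\end{theorem}
\begin{proof}
For (i) and (ii) see \cite[Theorem~1 and Proposition~3]{SZ}. Shift covariance holds because any two exhaustions of $\Z^d$ can be interlaced and so give the same limit. Both phases exist by \cite{ST,ACK,DSZ}, and the transition is unique by \cite{Pou}.
\end{proof}

As a factor of a $1$-dependent field, $\psi$ is mixing under shifts.

\subsection{Main Results on the VRJP}
The following is our only hypothesis. It holds for all $W>W_c$.

\begin{assumption}\label{ass}
The VRJP with weight $W$ is transient.
\end{assumption}

We can then define conductances and a speed measure by
\begin{equation}\label{eq:rcm}
\om(x,y):=W\psi(x)\psi(y)\quad(x\sim y),\qquad \theta(x):=2\psi(x)^2.
\end{equation}
Let $P^\om_x$ be the law of the associated random conductance model started at $x$, whose generator is
\[
\cL f(x):=\frac1{\theta(x)}\sum_{y\sim x}\om(x,y)\big(f(y)-f(x)\big).
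\]
We denote this walk by $Z$ as well, and its heat kernel by $p(t,x,y):=P^\om_x[Z_t=y]/\theta(y)$. Under $P_0^\om$ we define $Y$ by inverting the time change \eqref{eq:time}. The notation is justified by Proposition~\ref{prop:rep} below, which reformulates the representation in \cite{SZ} as
\begin{equation}\label{eq:rep}
\mathbf P=\E\big[\psi(0)\,P_0^\om\big].
\end{equation}

Homogenization results for this walk require moments of $\psi$ and $1/\psi$. For large $W$, the estimates of Disertori, Spencer and Zirnbauer \cite{DSZ} provide them up to an order that grows with $W$. Sabot and Zeng \cite[Theorem~3]{SZ} deduced a functional central limit theorem (FCLT) for large $W$, and Gerard \cite{Ger} used quenched Green function asymptotics in that regime. Less is known near $W_c$. Rapenne \cite{Rap} proved that $\psi_n(0)$ is uniformly integrable in the whole transient phase of $\Z^d$, and bounded in every $L^r$ in the transient phase on trees. Further integrability properties are studied in \cite{BLPS}.

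To our knowledge it has remained open whether the VRJP on $\Z^d$ can be transient without being diffusive. Anomalous behaviour above the critical weight does occur on finite trees \cite{PW}, and a non-standard phase has been proposed for the related Wegner model in high dimension \cite{AZ}. Our first two results rule out a transient, non-diffusive phase for the VRJP on $\Z^d$.

\begin{theorem}[Moments]\label{thm:mom}
Under Assumption~\ref{ass}, $\E[\psi(0)^r]<\infty$ for every $r\in\R$.
\end{theorem}

\begin{theorem}[FCLT]\label{thm:fclt}
Under Assumption~\ref{ass} there is $D=D(d,W)\in(0,\infty)$ such that the following holds under $P_0^\om$ for $\bP$-a.e.\ $\om$, and also under $\mathbf P$. As $n\to\infty$, the processes $(n^{-1}Y_{n^2t})_{t\ge0}$ and $(n^{-1}Z_{n^2t})_{t\ge0}$ converge in law to Brownian motions with covariance matrices $2D\,\mathrm{Id}$ and $\Sigma^2\,\mathrm{Id}$, respectively, where $\Sigma^2:=D/\E[\psi(0)^2]$.
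\end{theorem}

The constant $D$ is the effective conductivity of $\om$. Set
\[
k_t(x):=(2\pi\Sigma^2t)^{-d/2}\exp\big(-|x|^2/(2\Sigma^2t)\big),\qquad a:=\E[\theta(0)]^{-1}.
\]

\begin{theorem}[Local limit theorems]\label{thm:llt}
Let Assumption~\ref{ass} hold.
\begin{enumerate}[(i)]
\item $\bP$-a.s.\ and in $L^r(\bP)$ for every $r<\infty$,
\[
\lim_{t\to\infty}\,t^{d/2}\sup_{x\in\Z^d}\big|p(t,0,x)-a\,k_t(x)\big|=0.
\]
\item Let $\chi(x):=\E[\psi(0)\psi(x)^2]/\E[\psi(0)^2]$. Then $\chi(x)\to1$ as $|x|\to\infty$, and
\[
\lim_{t\to\infty}\,t^{d/2}\sup_{x\in\Z^d}\big|\mathbf P[Z_t=x]-\chi(x)\,k_t(x)\big|=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The factor $\chi$ records the reinforcement near the starting point. For instance, $\mathbf P[Z_t=0]\sim(\E[\psi(0)^3]/\E[\psi(0)^2])\,(2\pi\Sigma^2t)^{-d/2}$.

(ii) We do not prove a local limit theorem in the original time scale. Nor do we treat the edge-reinforced random walk, whose random weights can be close to zero and limit the integrability of $\psi$.
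\end{remark}

The route from moments to limit theorems is that of Andres and Taylor \cite{AT}. Their De Giorgi maximal inequality allows a general speed measure, which \eqref{eq:rcm} requires. Its constant is a polynomial in ergodic averages of the environment, so the maximal ergodic theorem turns quenched limits into annealed ones. We need this last step because the reinforced process is itself the annealed object.

The main new argument is the proof of Theorem~\ref{thm:mom}. We stop the VRJP each time its local time at the origin, relative to that at a distant boundary, has doubled. After such a time the process is again a VRJP, with larger weights. After many doublings the weights in a fixed large ball are so big that the ball acts as a single vertex. By Poudevigne's monotonicity theorem \cite{Pou} and the ergodic theorem, one more doubling then has arbitrarily small probability. Restarting at level crossings is reminiscent of Junk's argument for directed polymers \cite{Junk}, which gives some moment of order larger than one. Here reinforcement improves the bound at successive crossings, and this gives all moments.

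\subsection{Application to the $\bH^{2|2}$ Model}
Zirnbauer's $\bH^{2|2}$ sigma model \cite{Zir,DSZ} is a simplified model of the Anderson transition. Its bosonic fields can be described as follows \cite{ST,STZ}. In $V_n$ with wired boundary, the horospherical coordinates $(t,s)$ are such that $e^t$ has the law of $\psi_n$ and, given $t$, the field $se^t$ is centred Gaussian with covariance $\hG_n$. The infinite-volume pair is therefore $(\psi,\varphi)$, where $\varphi$ is, given $\beta$, a centred Gaussian field with covariance $\hG$.

If instead the model is given a uniform pinning $h>0$, then by \cite{BHS} the two-point function of $se^t$ converges in the infinite-volume limit to
\[
C_h(x):=\int_0^\infty e^{-ht}\,\mathbf P[Y_t=x]\,dt.
\]
We use this formula as the definition of $C_h$ for all $h\ge0$. For large $W$, the quadratic form of $C_h$ is bounded from above and below in \cite{DSZ} in terms of the Green function of a massive Laplacian, a property called quasi-diffusion there. We obtain exact diffusion in the whole transient phase. Let
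\[
G_0(x):=\frac{\Gamma(d/2-1)}{4\pi^{d/2}}\,|x|^{2-d}
\]
be the Green function of $-\Delta$ on $\R^d$.

\begin{theorem}[Two-point function]\label{thm:two}
Let Assumption~\ref{ass} hold, and let $D$ be as in Theorem~\ref{thm:fclt}.
\begin{enumerate}[(i)]
\item $C_0(x)=\E[\hG(0,x)]=\cov(\psi(0),\psi(x))$, and $C_0(x)\sim G_0(x)/D$ as $|x|\to\infty$.
\item For every $\xi\in\R^d$,
\[
\lim_{h\downarrow0}\,h\sum_{x\in\Z^d}e^{i\sqrt h\,\xi\cdot x}\,C_h(x)=\frac1{1+D|\xi|^2}.
\]
\end{enumerate}
\end{theorem}

For $f\in C_c(\R^d)$ and $x\in\Z^d$ put $f_n(x):=n^{-1-d/2}f(x/n)$, and let
\[
\cQ(f):=D^{-1}\iint f(x)\,G_0(x-y)\,f(y)\,dx\,dy.
\]

\begin{theorem}[Gaussian free field limit]\label{thm:gff}
Let Assumption~\ref{ass} hold and let $f,\tilde f\in C_c(\R^d)$. Then $(\ip{f_n}{\psi-1},\ip{\tilde f_n}{\varphi})$ converges in law to a pair of independent centred Gaussian variables with variances $\cQ(f)$ and $\cQ(\tilde f)$.
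\end{theorem}

\subsection{Notation}
The letter $c$ stands for a finite positive constant that may vary from line to line and may depend on $d$ and $W$. We write $|x|$ for the Euclidean norm, $B(x,r)$ for balls in the graph distance, and $\ip fg:=\sum_xf(x)g(x)$. For finite $B\subset\Z^d$,
\[
\|f\|_{r,B}^r:=\frac1{|B|}\sum_{x\in B}|f(x)|^r,\qquad \|f\|_{r,B,\theta}^r:=\frac1{\theta(B)}\sum_{x\in B}|f(x)|^r\theta(x).
\]
We set $\mu(x):=\sum_{y\sim x}\om(x,y)$, $\nu(x):=\sum_{y\sim x}1/\om(x,y)$ and $g(x,y):=\int_0^\infty p(t,x,y)\,dt$. Since $H\psi=0$, we have $\psi H(\psi f)=-\theta\cL f$. Inverting this identity in $V_n$ and letting $n\to\infty$ gives
\begin{equation}\label{eq:Gg}
\hG(x,y)=\psi(x)\psi(y)\,g(x,y).
\end{equation}
Finally, $I_w$ denotes an inverse Gaussian variable with density proportional to $z^{-3/2}e^{-w(z-1)^2/(2z)}$ on $(0,\infty)$. It has mean $1$, variance $1/w$, and finite moments of every real order.

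\subsection{Structure of the Paper}
Theorem~\ref{thm:mom} and the representation \eqref{eq:rep} are proved in Section~\ref{sec:mom}. Section~\ref{sec:llt} contains a heat kernel bound and the proofs of Theorems~\ref{thm:fclt} and~\ref{thm:llt}. The $\bH^{2|2}$ model is treated in Section~\ref{sec:sigma}. Assumption~\ref{ass} is in force from now on.

\section{Moments of the Mixing Field}\label{sec:mom}

\subsection{The VRJP on Finite Graphs}
Let $V$ be a finite set with symmetric weights $w_{jk}\ge0$, $j\ne k$, such that the edges of positive weight form a connected graph. We write $\sP^i_w$ and $\sE^i_w$ for the law and expectation of the VRJP on $V$ started at $i$, with jump rates $w_{jk}L_k(t)$. Its right-continuous filtration is $(\cF_t)$. We use three known results.

\begin{proposition}\label{prop:facts}
\begin{enumerate}[(i)]
\item Under $\sP^i_w$ there is a random field $u$, defined up to an additive constant, such that $L_j(t)/L_k(t)\to e^{u_j-u_k}$ a.s.\ for all $j,k$. Normalized by $u_i=0$, it has density
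\[
(2\pi)^{-\frac{|V|-1}2}\,e^{-\sum_ju_j-\sum_{\{j,k\}}w_{jk}(\cosh(u_j-u_k)-1)}\Big(\sum_{T}\prod_{\{j,k\}\in T}w_{jk}e^{u_j+u_k}\Big)^{1/2},
\]
where $T$ ranges over spanning trees. Given $u$, the time-changed process $Z$ is a Markov chain with rates $\frac12w_{jk}e^{u_k-u_j}$.
\item If $F:(0,\infty)\to[0,\infty)$ is convex and $\lambda\in[0,\infty)^V$ is non-zero, then
\[
\sE^i_w\Big[F\Big(\sum_j\lambda_je^{u_j-u_i}\Big)\Big]
\]
is non-increasing in each weight $w_{jk}$.
\item Let $V=U\cup\{\delta\}$ with $\delta\notin U$, let $\eta_j:=w_{j\delta}$, and let $H:=2\operatorname{diag}(\beta)-w|_{U\times U}$ for $\beta\in\R^U$. Then
\[
\pi^\eta(d\beta):=\mathbf 1_{\{H>0\}}\Big(\frac2\pi\Big)^{|U|/2}e^{-\frac12\ip 1{H1}-\frac12\ip\eta{H^{-1}\eta}+\ip\eta1}\frac{d\beta}{\sqrt{\det H}}
\]
is a probability measure. Under it, $H^{-1}\eta$ has the law of $(e^{u_j-u_\delta})_{j\in U}$ under $\sP_w^\delta$.
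\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is \cite[Theorem~2]{ST}. Part (ii) is the monotonicity theorem \cite[Theorem~6]{Pou}, in the form stated in \cite{PW}. For (iii) see \cite{STZ,LW,SZ}.
\end{proof}

Let $w_n$ be the weights on $V_n\cup\{\delta\}$ that equal $W$ on the edges inside $V_n$ and $\eta_n(x)$ on $\{x,\delta\}$. For these weights, $\pi^{\eta_n}$ is the law of $\beta|_{V_n}$ under $\bP$, see \cite{SZ}. Thus $\psi_n$ has the law of $e^{u-u_\delta}$ under $\sP^\delta_{w_n}$.

We record some standard consequences of Proposition~\ref{prop:facts}. First, the density in (i) shows that, for a non-negative function $F$ of the increments of $u$,
\begin{equation}\label{eq:pin}
\sE^j_w[F]=\sE^i_w\big[e^{u_j-u_i}F\big].\qquad\text{In particular,}\quad \sE^i_w\big[e^{u_j-u_i}\big]=1.
\end{equation}

Second, on a tree the density factorizes. The variables $e^{u_k-u_j}$, for edges $(j,k)$ directed away from $i$, are then independent and distributed as $I_{w_{jk}}$. By (ii), we may bound convex functionals by deleting all edges outside a spanning tree. Hence, if $i$ and $j$ are joined by a self-avoiding path of $\ell$ edges with weights at least $w_0$, then
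\begin{equation}\label{eq:path}
\sE_w^i\big[e^{r(u_j-u_i)}\big]\le\big(E[I_{w_0}^{\,r}]\big)^\ell,\qquad r\in\R\setminus(0,1).
\end{equation}
Using \eqref{eq:pin} as well, we get for every edge $\{j,k\}$ and every $i$ that
\begin{equation}\label{eq:edge}
\sE^i_w\big|e^{u_k-u_i}-e^{u_j-u_i}\big|=\sE^j_w\big|e^{u_k-u_j}-1\big|\le w_{jk}^{-1/2}.
\end{equation}

Third, fix $j\in U$ and condition on $(\beta_k)_{k\ne j}$ under $\pi^\eta$. By Schur's formula, $(H^{-1}\eta)_j=\check\eta/z$, where $z=1/H^{-1}(j,j)$ and $\check\eta>0$ does not depend on $\beta_j$. The conditional density of $z$ is proportional to $z^{-1/2}e^{-z/2-\check\eta^2/(2z)}$. So $(H^{-1}\eta)_j$ is conditionally distributed as $I_{\check\eta}$. Since $E[I_wF(I_w)]=E[F(1/I_w)]$, it follows that
\begin{equation}\label{eq:sym}
\E\big[\psi_n(x);\,\psi_n(x)>s\big]=\bP\big[\psi_n(x)<1/s\big],\qquad s>0.
\end{equation}

Fourth, for $\lambda\in[0,\infty)^U$,
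\begin{equation}\label{eq:RN}
\frac{d\pi^{\eta+\lambda}}{d\pi^\eta}=\exp\Big(-\ip\lambda{H^{-1}\eta-1}-\tfrac12\ip\lambda{H^{-1}\lambda}\Big).
\end{equation}
The right-hand side has mean one. Expanding to second order in $\lambda$ gives
\begin{equation}\label{eq:cov}
\cov_{\pi^\eta}\big((H^{-1}\eta)_j,(H^{-1}\eta)_k\big)=\int H^{-1}(j,k)\,d\pi^\eta.
\end{equation}

We shall also use the familiar fact that a stopped VRJP restarts as a VRJP.

\begin{lemma}\label{lem:restart}
Let $\tau$ be a stopping time and $w^\tau_{jk}:=w_{jk}L_j(\tau)L_k(\tau)$. On $\{\tau<\infty\}$ and given $\cF_\tau$, the process $(Y_{\tau+t},(L_j(\tau+t)/L_j(\tau))_j)_{t\geq0}$ is a time change of the VRJP with law $\sP^{Y_\tau}_{w^\tau}$ together with its local times. In particular, on $\{\tau<\infty\}$,
\begin{equation}\label{eq:mart}
\sE^i_w\big[e^{u_j-u_{Y_\tau}}\,\big|\,\cF_\tau\big]=L_j(\tau)/L_{Y_\tau}(\tau).
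\end{equation}
\end{lemma}
\begin{proof}
Put $L'_j:=L_j(\tau+\cdot)/L_j(\tau)$. While at $j$, the process jumps to $k$ at rate $w_{jk}L_k(\tau)L'_k$ per unit increase of $L_j$. This equals the rate $w^\tau_{jk}L_k'$ per unit increase of $L_j'$. The first claim follows from the strong Markov property of $(Y,L)$, with $\sum_j(L'_j-1)$ as the new clock. If $u'$ is the limiting field of the restarted process, then $e^{u_j-u_k}=e^{u_j'-u_k'}L_j(\tau)/L_k(\tau)$. Now \eqref{eq:pin} gives \eqref{eq:mart}.
\end{proof}

\subsection{Uniform Integrability and the Mixing Measure}
Since $\psi_n(x)\to\psi(x)>0$ a.s., the right-hand side of \eqref{eq:sym} tends to zero as $s\to\infty$, uniformly in $n$. This recovers the uniform integrability proved in \cite{Rap}. Therefore
\begin{equation}\label{eq:ui}
\psi_n(x)=\E\big[\psi(x)\,\big|\,\beta|_{V_n}\big],\qquad \E[\psi(x)]=1.
\end{equation}

\begin{proposition}\label{prop:rep}
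The representation \eqref{eq:rep} holds.
\end{proposition}
\begin{proof}
Let $F$ be an event determined by $Z$ up to its exit from $V_m$, and let $n>m$. Until it leaves $V_n$, the VRJP on $\Z^d$ evolves as under $\sP^0_{w_n}$. By Proposition~\ref{prop:facts} and \eqref{eq:pin},
\[
\mathbf P[F]=\E\big[\psi_n(0)\,P^{(n)}_0[F]\big],
\]
where $P_0^{(n)}$ is the law of the chain with rates $\frac12W\psi_n(y)/\psi_n(x)$. These rates converge a.s.\ to $\om(x,y)/\theta(x)$. Only finitely many of them affect $F$, so $P_0^{(n)}[F]\to P_0^\om[F]$. Also, $\psi_n(0)\to\psi(0)$ in $L^1$. Hence the two sides of \eqref{eq:rep} agree up to the exit time of every ball, which identifies them. (Neither process explodes, as Section~\ref{sec:llt} will show.)
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mom}}
The first step shows that large weights in one fixed ball suffice to make the field at the origin nearly deterministic.

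\begin{lemma}\label{lem:ball}
For every $\varepsilon>0$ there are $m$ and $N$ with the following property. Let $n\ge m$, and let $w\ge w_n$ be weights on $V_n\cup\{\delta\}$ that are at least $N$ on every edge inside $V_m$. Then
\[
\sE^0_w\big|e^{u_\delta-u_0}-1\big|\le\varepsilon.
\]
\end{lemma}
\begin{proof}
Let $\lambda$ be the uniform probability measure on $V_m$. By \eqref{eq:ui} and the mean ergodic theorem, we can fix $m$ such that $\E|\ip\lambda\psi-1|\le\varepsilon/2$. Normalize $u_\delta=0$. By \eqref{eq:pin},
\[
\sE^0_w\big|e^{u_\delta-u_0}-1\big|=\sE^\delta_w\big|e^{u_0}-1\big|
\le\sE^\delta_w\big|\ip\lambda{e^u}-1\big|+\max_{y\in V_m}\sE^\delta_w\big|e^{u_y}-e^{u_0}\big|.
\]
By Proposition~\ref{prop:facts}(ii), the first term on the right is at most $\E|\ip\lambda{\psi_n}-1|$. By \eqref{eq:ui} and Jensen's inequality, this is at most $\varepsilon/2$. Summing \eqref{eq:edge} along a shortest path from $0$ to $y$ bounds the second term by $mN^{-1/2}$. It remains to take $N=(2m/\varepsilon)^2$.
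\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mom}]
Fix $r\ge1$. Take $m$ and $N$ from Lemma~\ref{lem:ball} with $\varepsilon=2^{-r-1}$, and let $n\ge m$. We work under $\sP:=\sP^0_{w_n}$, with expectation $\sE$, and define
\[
\tau_k:=\inf\big\{t\ge0:L_0(t)>2^kL_\delta(t)\big\},\qquad q_k:=\sP[\tau_k<\infty],\qquad k\ge0.
\]
The ratio $L_0/L_\delta$ is continuous and increases only while $Y$ is at $0$. So on $\{\tau_k<\infty\}$,
\begin{equation}\label{eq:attau}
Y_{\tau_k}=0,\qquad L_0(\tau_k)=2^kL_\delta(\tau_k)\ge2^k.
\end{equation}

\emph{Step 1: One doubling.} Let $w$ be any weights on $V_n\cup\{\delta\}$. Under $\sP_w^0$, \eqref{eq:mart} and \eqref{eq:attau} show that $e^{u_\delta-u_0}$ has conditional mean $1/2$ given $\cF_{\tau_1}$ on $\{\tau_1<\infty\}$. Its unconditional mean is one. Hence
\begin{equation}\label{eq:double}
\sP_w^0[\tau_1<\infty]=2\,\sE_w^0\big[1-e^{u_\delta-u_0};\,\tau_1<\infty\big]\le2\,\sE_w^0\big[(1-e^{u_\delta-u_0})_+\big]=\sE^0_w\big|e^{u_\delta-u_0}-1\big|.
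\end{equation}
Put $R:=(N/W)^{1/2}$ and
\[
A_k:=\big\{\tau_k<\infty\text{ and }L_y(\tau_k)\ge R\text{ for all }y\in V_m\big\}\in\cF_{\tau_k}.
\]
Local times are at least one, so $w_n^{\tau_k}\ge w_n$. On $A_k$ we also have $w_n^{\tau_k}\ge N$ on the edges inside $V_m$. By Lemma~\ref{lem:restart}, \eqref{eq:double} and Lemma~\ref{lem:ball},
\begin{equation}\label{eq:good}
\sP\big[\tau_{k+1}<\infty\,\big|\,\cF_{\tau_k}\big]=\sP^0_{w_n^{\tau_k}}[\tau_1<\infty]\le2^{-r-1}\qquad\text{on }A_k.
\end{equation}

\emph{Step 2: The ball is reinforced.} Let $y\in V_m$. By \eqref{eq:attau}, \eqref{eq:mart} and Jensen's inequality, on $\{\tau_k<\infty\}$,
\[
\Big(\frac{2^k}{L_y(\tau_k)}\Big)^{r}\le\Big(\frac{L_y(\tau_k)}{L_0(\tau_k)}\Big)^{-r}\le\sE\big[e^{-r(u_y-u_0)}\,\big|\,\cF_{\tau_k}\big].
\]
Markov's inequality, \eqref{eq:path} and a union bound give
\begin{equation}\label{eq:bad}
\sP\big[\{\tau_k<\infty\}\setminus A_k\big]\le K\,2^{-kr},\qquad K:=|V_m|\,R^r\big(E[I_W^{-r}]\big)^m.
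\end{equation}
The constant $K$ depends neither on $n$ nor on $k$.

\emph{Step 3: Iteration.} By \eqref{eq:good} and \eqref{eq:bad},
\[
q_{k+1}\le2^{-r-1}q_k+K2^{-kr}.
\]
Since $q_0\le1$, induction gives $q_k\le K'2^{-kr}$ with $K':=1\vee2^{r+1}K$. Now $L_0(t)/L_\delta(t)\to e^{u_0-u_\delta}$, so $e^{u_0-u_\delta}>2^k$ implies $\tau_k<\infty$. By \eqref{eq:sym} and \eqref{eq:pin},
\[
\bP\big[\psi_n(0)<2^{-k}\big]=\E\big[\psi_n(0);\,\psi_n(0)>2^k\big]=\sP\big[e^{u_0-u_\delta}>2^k\big]\le K'2^{-kr}.
\]
Thus $\sup_{n\ge m}\E[\psi_n(0)^s]<\infty$ for $|s|<r$. As $r$ was arbitrary, Fatou's lemma finishes the proof.
\end{proof}

Together with \eqref{eq:ui}, the theorem shows that $\psi_n(x)\to\psi(x)$ in $L^r(\bP)$ for all $r<\infty$.

\section{Local Limit Theorems and the FCLT}\label{sec:llt}

We first check that \eqref{eq:rcm} falls within the framework of \cite{AT}. The conductances are stationary and ergodic. By Theorem~\ref{thm:mom}, the variables $\om(e)^{\pm1}$ and $\theta(0)^{\pm1}$ have all moments. Moreover, $\theta$ is a function of $\om$. Indeed, if $x$ has even coordinate sum, then $\psi(x)/\psi(0)$ is an alternating product of conductances, and by mixing the averages of these ratios converge to $1/\psi(0)$.

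Therefore \cite[Theorems~1.2 and~1.5, Remark~1.3]{AT} apply. The first of these results goes back to \cite{ADS}. The limiting covariance matrix is scalar, because the law of $\psi$ is invariant under the symmetries of the lattice. We obtain the following.

\begin{proposition}\label{prop:AT}
There is $D\in(0,\infty)$ such that the following holds for $\bP$-a.e.\ $\om$, with $\Sigma^2=2D/\E[\theta(0)]$. Under $P_0^\om$, the process $(n^{-1}Z_{n^2t})_{t\ge0}$ converges in law to a Brownian motion with covariance $\Sigma^2\,\mathrm{Id}$. For all $K>0$ and $0<T_1<T_2$,
\begin{equation}\label{eq:qllt}
\lim_{n\to\infty}\sup_{|x|\le K}\sup_{t\in[T_1,T_2]}\big|n^dp(n^2t,0,\lfloor nx\rfloor)-a\,k_t(x)\big|=0.
\end{equation}
\end{proposition}

\subsection{Maximal Inequality and a Heat Kernel Bound}
To integrate \eqref{eq:qllt} over the environment and over time, we need a bound that also holds for small $t$ and large $x$.

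\begin{proposition}\label{prop:hk}
There is a random variable $\Xi$ with all moments finite such that
\[
p(t,0,y)\le\Xi\,\big(1\vee\sqrt t\vee|y|\big)^{-d},\qquad t>0,\ y\in\Z^d.
\]
\end{proposition}

We derive this from the following deterministic estimate. It is \cite[Theorem~2.3]{AT} with $p=q=r=2d$ and $\Delta=1/(d+2)$. For $t_0\in\R$ and $x_0\in\Z^d$ put $B_\sigma:=B(x_0,\sigma n)$ and $Q_\sigma:=[t_0-\sigma n^2,t_0]\times B_\sigma$. Let $b:=4d/(2d-1)$ and
\[
\cA:=\|1\vee(\mu/\theta)\|_{2d,B_1,\theta}\,\|1\vee\nu\|_{2d,B_1}\,\|1\vee\theta\|^2_{2d,B_1}\,\|1\vee(1/\theta)\|_{1,B_1}.
\]

\begin{proposition}[Maximal inequality]\label{prop:max}
There are $N_1$, $\kappa$ and $c$, depending only on $d$, with the following property. Let $n\ge N_1$ and let $v\ge0$ solve $\partial_tv=\cL v$ on $Q_1$. If $1/2\le\sigma'<\sigma\le1$ and $\sigma-\sigma'>n^{-1/(d+2)}$, then
\[
\max_{Q_{\sigma'}}v\le c\Big(\frac{\cA}{(\sigma-\sigma')^2}\Big)^{\kappa}\Big(\frac1{\sigma n^2}\int_{t_0-\sigma n^2}^{t_0}\|v_t\|^2_{b,B_\sigma,\theta}\,dt\Big)^{1/2}.
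\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:hk}]
The interpolation below follows \cite[Sections~3 and~4]{AT}. Let $\rho:=\sqrt t\vee|y|$, and assume for now that $\rho$ exceeds a large constant depending on $d$. Take $(t_0,x_0)=(t,y)$ and $n=\lfloor\rho/2\rfloor$. Set $v(s,x):=p(s,0,x)$ for $s\ge0$ and $v(s,x):=0$ for $s<0$. Either $Q_1$ contains only positive times, or $B_1$ is at distance at least $2$ from the origin. In both cases $\partial_sv=\cL v$ on $Q_1$.

Write $M(\sigma):=\max_{Q_\sigma}v$. We have $\sum_xv(s,x)\theta(x)\le1$ for all $s$. By the Cauchy--Schwarz inequality, $\theta(B_\sigma)^{-1}\le c\cA n^{-d}$. Hence
\[
\|v_s\|_{b,B_\sigma,\theta}\le M(\sigma)^{1-1/b}\big(c\cA n^{-d}\big)^{1/b}\quad\text{for }s\in[t_0-\sigma n^2,t_0],
\]
and also $M(1)\le\max_{B_1}\theta^{-1}\le c\cA n^d$. By Proposition~\ref{prop:max} and Young's inequality, for any $\varepsilon\in(0,1)$,
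\[
M(\sigma')\le\varepsilon M(\sigma)+c_\varepsilon\,\cA^{\kappa b+1}(\sigma-\sigma')^{-2\kappa b}\,n^{-d}.
\]
We apply this along $\sigma_j:=1-2^{-j-1}$ for $0\le j\le J:=\lfloor(\log_2n)/(2d+4)\rfloor$. For large $n$ these radii satisfy the spacing condition. With $\varepsilon:=2^{-2\kappa b-1}\wedge2^{-2d(2d+4)}$, the resulting series converges and $\varepsilon^J\le cn^{-2d}$. Thus
\begin{equation}\label{eq:hkA}
p(t,0,y)\le M(1/2)\le\varepsilon^JM(1)+c\cA^{\kappa b+1}n^{-d}\le c\cA^{\kappa b+1}n^{-d}.
\end{equation}

Now $B_1\subset B(0,cn)$. By \eqref{eq:rcm} and H\"older's inequality, there is $\ell=\ell(d)\ge2$ such that $\cA\le c\,\Xi_0^\ell$, where
\[
\Xi_0:=\sup_{j\ge0}\big\|\psi+1/\psi\big\|_{\ell,V_j}.
\]
For bounded $\rho$ we simply use $p(t,0,y)\le1/\theta(y)\le c\,\Xi_0^2$. By Theorem~\ref{thm:mom} and the $L^r$ maximal ergodic theorem \cite[Chapter~6]{Kre}, $\Xi_0$ has all moments. So we may take for $\Xi$ a constant multiple of a power of $\Xi_0$.
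\end{proof}

\subsection{Proof of Theorem~\ref{thm:llt}}
Let
\[
\Delta_t:=t^{d/2}\sup_{x}|p(t,0,x)-ak_t(x)|.
\]
By \eqref{eq:qllt} with $n=\lfloor\sqrt t\rfloor$, the contribution of $|x|\le K\sqrt t$ tends to zero a.s.\ for every $K$. By Proposition~\ref{prop:hk}, the contribution of the remaining $x$ is at most $(\Xi+c)K^{-d}$. Hence $\Delta_t\to0$ a.s. Since $\Delta_t\le\Xi+c$, the convergence also holds in every $L^r$. This proves (i).

By \eqref{eq:rep}, $\mathbf P[Z_t=x]=\E[\psi(0)\theta(x)p(t,0,x)]$. Also, $\chi(x)=a\,\E[\psi(0)\theta(x)]$. Therefore
\[
t^{d/2}\big|\mathbf P[Z_t=x]-\chi(x)k_t(x)\big|\le\|\psi(0)\|_{L^4}\,\|\theta(0)\|_{L^4}\,\|\Delta_t\|_{L^2},
\]
which tends to zero uniformly in $x$. Finally, $\chi(x)\to1$ by mixing, Theorem~\ref{thm:mom} and \eqref{eq:ui}. \qed

\subsection{Proof of Theorem~\ref{thm:fclt}}
The quenched statement for $Z$ is part of Proposition~\ref{prop:AT}. To pass to $Y$ we determine the growth of the time change.

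\begin{lemma}\label{lem:clock}
For $\bP$-a.e.\ $\om$, $P_0^\om$-a.s., $\Lambda^{-1}(s)/s\to a$ as $s\to\infty$.
\end{lemma}
\begin{proof}
Let $S_x(s)$ be the time that $Z$ spends at $x$ during $[0,s]$. By \eqref{eq:time}, $S_x=L_x^2-1$ at corresponding times, so
\[
\Lambda^{-1}(s)=\sum_x\big(\sqrt{1+S_x(s)}-1\big)=\int_0^s\frac{dr}{2\sqrt{1+S_{Z_r}(r)}}.
\]
Under $\mathbf Q:=a\,\E[\theta(0)P_0^\om]$, the environment seen from $Z$, together with the increments of $Z$, is stationary, reversible and ergodic \cite{DFGW}. The function $S\mapsto\sqrt{1+S}-1$ is concave and vanishes at zero, so $\Lambda^{-1}$ is subadditive along the path. By Kingman's theorem, $\Lambda^{-1}(s)/s$ converges $\mathbf Q$-a.s.\ to the limit $\alpha$ of its means.

By reversibility, $S_{Z_r}(r)$ and $S_0(r)$ have the same law under $\mathbf Q$. Under $P_0^\om$, the variable $S_0(\infty)$ is exponential with mean $\theta(0)g(0,0)=2\hG(0,0)$. Hence
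\[
\alpha=a\,\E\big[\psi(0)^2F(\hG(0,0))\big],\qquad F(z):=\int_0^\infty\frac{e^{-r}\,dr}{\sqrt{1+2zr}}.
\]

To evaluate this, let $T$ be the hitting time of $\delta$ under $\sP^0_{w_n}$. Since $L_\delta(T)=1$, \eqref{eq:mart} gives
\begin{equation}\label{eq:hit}
\sE^0_{w_n}\big[e^{u_x-u_\delta}\,\big|\,\cF_T\big]=L_x(T),\qquad x\in V_n.
\end{equation}
In particular, $\sE^0_{w_n}[e^{u_0-u_\delta}/L_0(T)]=1$. Given $u$, the variable $L_0(T)^2-1$ is the time that $Z$ spends at $0$ before hitting $\delta$. It is exponential with mean $2\hG_n(0,0)$ when $e^{u-u_\delta}=\psi_n$, by the argument leading to \eqref{eq:Gg}. So by \eqref{eq:pin},
\[
\E\big[\psi_n(0)^2F(\hG_n(0,0))\big]=1.
\]
The function $F$ is bounded and continuous, and $\psi_n(0)\to\psi(0)$ in $L^2$. Letting $n\to\infty$ gives $\alpha=a$.
\end{proof}

By Lemma~\ref{lem:clock}, $n^{-2}\Lambda(n^2t)\to t/a$ locally uniformly in $t$. Since $Y_t=Z_{\Lambda(t)}$, the rescaled process $Y$ converges under $P_0^\om$ to a Brownian motion with covariance $(\Sigma^2/a)\,\mathrm{Id}=2D\,\mathrm{Id}$. The statements under $\mathbf P$ follow from \eqref{eq:rep} by dominated convergence. \qed

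\section{Applications to the $\bH^{2|2}$ Model}\label{sec:sigma}

\subsection{Proof of Theorem~\ref{thm:two}}
We begin with the Green function of the conductance model.

\begin{lemma}\label{lem:green}
For every $y$, $g(0,y)$ has all moments. Further, a.s.\ and in $L^r(\bP)$ for every $r<\infty$,
\[
\lim_{|y|\to\infty}|y|^{d-2}\big(g(0,y)-G_0(y)/D\big)=0.
\]
\end{lemma}
\begin{proof}
The first claim follows from Proposition~\ref{prop:hk}, as $d\ge3$. Note that $a\int_0^\infty k_t(y)\,dt=2aG_0(y)/\Sigma^2=G_0(y)/D$. With $n:=\lfloor|y|\rfloor$ we therefore have
\[
n^{d-2}\big(g(0,y)-G_0(y)/D\big)=\int_0^\infty\big(n^dp(n^2t,0,y)-a\,k_t(y/n)\big)\,dt.
\]
By \eqref{eq:qllt}, a.s.\ the integrand tends to zero for every $t>0$. By Proposition~\ref{prop:hk}, it is bounded in modulus by $(\Xi+c)(1\vee t)^{-d/2}$. Dominated convergence gives both modes of convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
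(i) Let $T_n$ be the exit time of $Y$ from $V_n$. By \eqref{eq:hit}, \eqref{eq:pin} and \eqref{eq:cov}, for $x\in V_n$,
\[
\mathbf E[L_x(T_n)]-1=\E[\psi_n(0)\psi_n(x)]-1=\E[\hG_n(0,x)].
\]
As $n\to\infty$, the left-hand side increases to $C_0(x)$ and the right-hand side to $\E[\hG(0,x)]$. The middle term converges to $\cov(\psi(0),\psi(x))$. This proves the identities. By \eqref{eq:Gg}, Lemma~\ref{lem:green} and the Cauchy--Schwarz inequality,
\[
\E[\hG(0,x)]=\E[\psi(0)\psi(x)]\,G_0(x)/D+o(|x|^{2-d}).
\]
Since $\E[\psi(0)\psi(x)]\to1$ by mixing, (i) follows.

(ii) By Theorem~\ref{thm:fclt} and bounded convergence,
\[
h\sum_xe^{i\sqrt h\,\xi\cdot x}C_h(x)=\int_0^\infty e^{-t}\,\mathbf E\big[e^{i\sqrt h\,\xi\cdot Y_{t/h}}\big]\,dt\longrightarrow\int_0^\infty e^{-t-D|\xi|^2t}\,dt=\frac1{1+D|\xi|^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gff}}
For finitely supported $\lambda:\Z^d\to\R$ write
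\[
X(\lambda):=\ip\lambda{\psi-1},\qquad T(\lambda):=\ip\lambda{\hG\lambda}.
\]

\begin{lemma}\label{lem:form}
For $f\in C_c(\R^d)$, $T(f_n)\to\cQ(f)$ in $L^1(\bP)$.
\end{lemma}
\begin{proof}
Put $\bar g(z):=G_0(z)/D$ for $z\ne0$, and $\bar g(0):=0$. By \eqref{eq:Gg},
\[
T(f_n)=n^{-d-2}\sum_{x,y}f(x/n)f(y/n)\,\psi(x)\psi(y)\,g(x,y).
\]
By stationarity and Lemma~\ref{lem:green}, replacing $g(x,y)$ with $\bar g(y-x)$ causes an error whose $L^1$ norm is at most
\[
c_f\,n^{-2}\sum_{|z|\le c_fn}\|g(0,z)-\bar g(z)\|_{L^2}=o(1).
\]
For $x/n$ in the support of $f$, the coefficients $\gamma_x(y):=n^{-2}f(y/n)\bar g(y-x)$ satisfy $\sum_y|\gamma_x(y)|\le c_f$ and $\max_y|\gamma_x(y)|\le c_fn^{-2}$. The covariance $C_0$ of $\psi$ is bounded and vanishes at infinity. So $\ip{\gamma_x}{\psi-1}\to0$ in $L^2$, uniformly in $x$. Thus we may replace $\psi(y)$ with $1$, at the cost of an error that is $o(1)$ in $L^1$. By symmetry we may then do the same for $\psi(x)$. What remains is a Riemann sum converging to $\cQ(f)$.
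\end{proof}

\begin{lemma}\label{lem:exp}
Let $\lambda\ge0$ be finitely supported, and set $\Phi(\lambda):=e^{-X(\lambda)-T(\lambda)/2}$. Then $\E[\Phi(\lambda)]=1$ and, for every $K>0$,
\[
\E\big[\Phi(\lambda);\,T(\lambda)>K\big]\le\E[T(\lambda)]/K,\qquad \E\big[\Phi(\lambda)^2;\,T(\lambda)\le K\big]\le e^K.
\]
\end{lemma}
\begin{proof}
Let $V_N$ contain the support of $\lambda$. Define $\Phi_N$ like $\Phi$, with $(\psi_N,\hG_N)$ in place of $(\psi,\hG)$. By \eqref{eq:RN}, $\Phi_N(\lambda)=d\pi^{\eta_N+\lambda}/d\pi^{\eta_N}$. This density is bounded by $e^{\ip\lambda1}$ and converges a.s.\ to $\Phi(\lambda)$. Hence $\E[\Phi(\lambda)]=1$.

By \eqref{eq:cov}, $\E[\Phi_N(\lambda)\ip\lambda{\hG_N\lambda}]$ is the variance of $\ip\lambda{e^{u-u_\delta}}$ under $\sP^\delta_w$, where $w$ is obtained from $w_N$ by adding $\lambda_x$ to the weight of each edge $\{x,\delta\}$. By Proposition~\ref{prop:facts}(ii), this is at most the variance for $w_N$, which equals $\E[\ip\lambda{\hG_N\lambda}]\le\E[T(\lambda)]$. Fatou's lemma gives $\E[\Phi(\lambda)T(\lambda)]\le\E[T(\lambda)]$, and the first bound follows. The second follows from $\Phi(\lambda)^2=\Phi(2\lambda)e^{T(\lambda)}$.
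\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
Write $f=f^+-f^-$ with $f^\pm\ge0$. By Theorem~\ref{thm:two}(i), the centred variables $X(f_n^\pm)$ have variances $\E[T(f_n^\pm)]$. These are bounded by Lemma~\ref{lem:form}, so the pair $(X(f_n^+),X(f_n^-))$ is tight. Let $(X^+,X^-)$ be a subsequential limit in law.

Fix $s_+,s_-\ge0$ and put $\lambda_n:=s_+f_n^++s_-f_n^-$. By Lemmas~\ref{lem:form} and~\ref{lem:exp}, the variables $\Phi(\lambda_n)$ are uniformly integrable with mean one, and $T(\lambda_n)$ converges to a constant. Therefore
\[
E\big[e^{-s_+X^+-s_-X^-}\big]=\exp\Big(\tfrac12\cQ(s_+f^++s_-f^-)\Big).
\]
A Laplace transform that is finite on an open set determines the law. So $(X^+,X^-)$ is centred Gaussian, and $X(f_n)$ converges in law to a centred Gaussian variable with variance $\cQ(f)$.

Finally, given $\beta$, the variable $\ip{\tilde f_n}\varphi$ is centred Gaussian with variance $T(\tilde f_n)$. By Lemma~\ref{lem:form}, for $\xi,\tilde\xi\in\R$,
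\[
\E\Big[e^{i\xi X(f_n)+i\tilde\xi\ip{\tilde f_n}\varphi}\Big]=\E\Big[e^{i\xi X(f_n)-\tilde\xi^2T(\tilde f_n)/2}\Big]\longrightarrow e^{-\xi^2\cQ(f)/2-\tilde\xi^2\cQ(\tilde f)/2}.\qedhere
\]
\end{proof}

\end{document}
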